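# Generic lifts of unipotent classes in disconnected groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathcal O$ be a complete discrete valuation ring with fraction field $F$ and with uncountable, algebraically closed residue field $\mathbf k$. Let $G$ be a reductive group over $\mathcal O$, possibly disconnected. Two elements of $G(\mathcal O)$ which are conjugate under $G^0(F)$ need not have conjugate reductions in $G(\mathbf k)$. We prove that a unipotent class can nevertheless be recovered from a generic lift (see 6.2):

*Let $\mathbf c$ be a unipotent $G^0(\mathbf k)$-class in $G(\mathbf k)$ and let $\gamma\in G(\mathcal O)$ be a very general element with reduction in $\mathbf c$. If a $G^0(F)$-conjugate of $\gamma$ lies in $G(\mathcal O)$, then the class of its reduction has $\mathbf c$ in its closure. In particular, very general lifts of distinct classes are not conjugate.*

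There is no restriction on the characteristic of $F$ or of $\mathbf k$.

The question goes back to Kazhdan and Lusztig [KL, §9]. For connected $G$ and $F=\mathbf C((t))$ they attached to $\mathbf c$ the conjugacy class in the Weyl group which describes the centralizer of a generic lift, and they conjectured that this map is injective. Yun [Y] proved the conjecture by showing that $\mathbf c$ is the unique minimal reduction of its generic lift; he treats classical and exceptional groups separately. Lusztig [L3, §6] predicted that the fibres of the analogous maps for all parahoric subgroups are described by representations of the Weyl group, and Chua [C1], [C2] proved this, again over $\mathbf C((t))$.

In small residue characteristic there are additional unipotent classes, some of them outside the identity component. Maximal tori can be wildly ramified and vary in continuous families, and the centralizer of a generic lift no longer determines the class (see 6.4). Lusztig's map [L2] from Weyl group classes to unipotent classes is still defined, but it carries no information about lifts. We therefore work with the conjugacy classes of the lifts themselves.

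Our main result, Theorem 5.5, applies to every reductive group over $F$, even a wildly ramified one, and to all its parahoric subgroups. To a unipotent class $\mathbf c$ in the possibly disconnected reductive group attached to a parahoric subgroup we associate an irreducible representation $E_{\mathbf c}$ of a finite Weyl group, realized in a polynomial ring $R$.

*A generic lift of $\mathbf c$ has a conjugate which reduces into the closure of $\mathbf c'$ if and only if $E_{\mathbf c}$ lies in the ideal generated by $E_{\mathbf c'}$. The generic lifts of $\mathbf c$ and of $\mathbf c'$ give the same conjugacy classes if $E_{\mathbf c}\cong E_{\mathbf c'}$, and have no conjugacy class in common otherwise.*

Theorem 4.3 gives a related criterion for arbitrary topologically unipotent elements. We do not settle the extension to this setting of Yun's conjecture that non-generic elements also have a unique minimal reduction; see [WWW] for classical groups over $\mathbf C((t))$.

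Of the theory of unipotent classes we use only their finiteness [L1, 1.15] and Spaltenstein's dimension formula [Sp]. Granting these, the argument does not distinguish types, and it also gives a uniform proof of the original conjecture (see 6.3). The polynomials we use are those of Joseph [J] and Hotta [H]. The deformation in §3 is an affine version of a familiar construction of the Weyl group from the Steinberg variety [CG, §3.4]. The idea of detecting reductions by Springer representations in the cohomology of an affine Springer fibre appears in [C1], [C2].

## Contents

1. Preliminaries on parahoric subgroups.
2. The polynomial attached to a unipotent class.
3. A variety of pairs.
4. Reductions of a topologically unipotent element.
5. Generic lifts.
6. Special parahoric subgroups.

## 1. Preliminaries on parahoric subgroups

**1.1.** We keep $\mathcal O,F,\mathbf k$ as above. Let $p$ be the characteristic exponent of $\mathbf k$. If $p=1$ we fix a coefficient field $\mathbf k\subset\mathcal O$.

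If $p>1$, varieties and algebraic groups over $\mathbf k$ are replaced by their perfections [Z, Appendix A]. This does not affect étale cohomology. Fundamental classes are then defined up to a power of $p$, which will be immaterial. With this convention, Zariski's main theorem shows that a bijective morphism from an irreducible variety to a smooth one is an isomorphism.

Cohomology has coefficients in $\bar{\mathbf Q}_l$, where $l\ne p$, and Tate twists are omitted. If a torus $T$ acts on a variety $X$, we write $H_T^*(X)$ and $H^T_*(X)$ for equivariant cohomology and Borel–Moore homology. In each degree these are computed on $X\times^T\mathbf E$, where $\mathbf E\to\mathbf E/T$ is the standard $T$-bundle over a product of large projective spaces.

(a) *For any irreducible closed subvariety $V\subset X$, not necessarily $T$-stable, some $\xi\in H^T_{2\dim V}(X)$ has non-equivariant image $[V]$.*

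Indeed, trivialize $\mathbf E$ over a dense open set $O\subset\mathbf E/T$ and take the class of the closure of $V\times O$ in $X\times^T\mathbf E$.

**1.2.** Let $G$ be a smooth affine algebraic group over $F$ with $G^0$ reductive, and let $\Gamma=G^0(F)$. Fix a maximal $F$-split torus $A$ of $G^0$ and an alcove $\mathfrak a$ in its apartment. Let $I\subset\Gamma$ be the corresponding Iwahori subgroup and $\tilde W$ the Iwahori–Weyl group. For $y\in\tilde W$ let $\dot y\in N_\Gamma(A)$ be a representative.

We recall some facts from [BT], from [PR], [R] in equal characteristic, and from [Z], [BS] in mixed characteristic.

A parahoric subgroup $P\supset I$ has congruence subgroups $P_n$, $n\ge1$. They form a basis of neighbourhoods of $1$, and each $P/P_n$ is a connected affine algebraic group over $\mathbf k$. If $P^+$ is the pro-unipotent radical, then $P/P^+$ is reductive with Borel subgroup $I/P^+$. The multiplicative section $\mathbf k^*\to\mathcal O^*$ embeds $T=X_*(A)\otimes\mathbf k^*$ in $I$, and $I=TI^+$ is a semidirect product.

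The set $\mathcal B=\Gamma/I$ is an increasing union of projective varieties. Its $I$-orbits are the affine spaces $\mathcal B(y)=I\dot yI/I$, $y\in\tilde W$.

(a) *The orbit map $I^+\to\mathcal B(y)$ has a section. Thus $I^+\cong\mathcal B(y)\times H_y$, where $H_y=I^+\cap\dot yI\dot y^{-1}$.*

(b) *$\mathcal B(y)$ is built from a point by successive $T$-equivariant fibrations in affine lines. On the lines through the images of $\dot yI$, the torus $T$ acts by nonzero multiples of the gradients of the affine roots separating $\mathfrak a$ from $y\mathfrak a$.*

A *bounded set* will mean a closed subset of $\mathcal B$ which is a finite union of $I$-orbits. There are countably many bounded sets. If $\Omega$ is one, then for large $n$ we have $I_n\subset xP^+x^{-1}$ for all $xI\in\Omega$ and all $P\supset I$. Whenever $\Omega$ and $n$ occur together, $n$ is assumed to be that large.

**1.3.** We fix $\sigma\in G(F)$ which normalizes $A$ and $I$ and satisfies $\sigma^e\in I^+$ for some power $e$ of $p$. For example, $\sigma$ can be $1$, or a pinned automorphism of order $p$, or an element of $PGL_p(F)$ which rotates $\mathfrak a$.

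From now on parahoric subgroups are assumed to contain $I$ and to be normalized by $\sigma$. Put $\hat P=\langle\sigma\rangle P$. Then $\hat P/P_n$ is an algebraic group whose group of components has order dividing $e$. The quotient $\hat P/P^+$ is reductive in the sense of [L1]. As the last example shows, it can be disconnected even if $G$ is connected.

**1.4.** Let $S=T^\sigma$ and $T_1=\{\sigma^{-1}t\sigma t^{-1};t\in T\}$. By [L1, 1.2] we have $T=S^0T_1$. For $t\in S\cap T_1$, the product $\prod_{i=0}^{e-1}\sigma^it\sigma^{-i}$ equals both $t^e$ and $1$, so $t=1$. Hence $S$ is a torus and $T=S\times T_1$.

For $s\in S$ put $\mathcal U_s=\sigma sT_1I^+$. These sets partition $\sigma I$ and are stable under conjugation by $I$. Modulo $I^+$, the set $\mathcal U_s$ is the $T$-class of $\sigma s$, whose semisimple part is $s$. So $\mathcal U:=\mathcal U_1$ consists of the elements of $\sigma I$ which are unipotent modulo $I^+$.

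Let $R=\bigoplus_mR^m$ be the symmetric algebra of $(X^*(T)\otimes\bar{\mathbf Q}_l)^\sigma$, viewed as a subalgebra of $H^*_T(\mathrm{point})$. The variety $\mathcal U_s/I_n$ is fibred in affine spaces over $T/S$. Therefore

(a) *the map $R\to H_T^*(\mathcal U_s/I_n)=H^*_{I/I_n}(\mathcal U_s/I_n)$ is an isomorphism.*

The group $\tilde W^\sigma$ acts on $R$ through a finite group $W$. Let $W_P\subset W$ be the image of $\{y\in\tilde W^\sigma;\dot y\in P\}$.

For a bounded set $\Omega$, the Chern classes of the $T$-bundle $\Gamma/I^+\to\mathcal B$ give a homomorphism $\rho:R\to H^*_T(\Omega)$. We use the same letter for its pullbacks and for its non-equivariant version. Since $\mathcal B(y)$ is an affine space containing the fixed point $\dot yI$, we have

(b) *$\rho(f)=y(f)$ in $H_T^*(\mathcal B(y))$, for $y\in\tilde W^\sigma$ and $f\in R$.*

**1.5.** We call $\gamma\in\sigma\Gamma$ *topologically unipotent* if it is $\Gamma$-conjugate to an element of $\mathcal U$.

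If $\gamma\in\mathcal U$ and $x^{-1}\gamma x\in\sigma P$ with $x\in\Gamma$, then $x^{-1}\gamma x$ is unipotent modulo $P^+$. To see this, apply the homomorphism of algebraic groups $(\hat I\cap x\hat Px^{-1})/I_n\to\hat P/P^+$, defined for large $n$. Thus for topologically unipotent $\gamma$ we can put
$$\mathcal B_\gamma=\{xI;\ x^{-1}\gamma x\in\sigma I\}=\{xI;\ x^{-1}\gamma x\in\mathcal U\}.$$

Let $J_\gamma$ be the set of $f\in R$ such that $\int_C\rho(f)=0$ for every irreducible projective subvariety $C\subset\mathcal B_\gamma$. Only the component of $f$ of degree $\dim C$ contributes to the integral. The product of a cycle with the Chern class of a line bundle is a cycle, so $J_\gamma$ is a homogeneous ideal. It depends only on the $\Gamma$-class of $\gamma$.

## 2. The polynomial attached to a unipotent class

**2.1.** For a parahoric subgroup $P$ put
$$L=P/P^+,\qquad D=\sigma P/P^+,\qquad B=I/P^+,\qquad\mathfrak u=\mathcal U/P^+.$$
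For unipotent $g\in D$, the variety
$$\mathcal B^P_g=\{hB\in L/B;\ h^{-1}gh\in\mathfrak u\}$$
parametrizes the Borel subgroups normalized by $g$. It is non-empty [L1, 1.4]. If $\gamma\in\sigma P$ maps to $g$, then $\gamma$ is topologically unipotent and $\mathcal B^P_g=\mathcal B_\gamma\cap(P/I)$.

Let $\mathbf c$ be the $L$-class of $g$ and put $\delta(\mathbf c)=\dim\mathcal B_g^P$. We need two known results, valid in all characteristics.

(a) *$D$ contains finitely many unipotent $L$-classes* [L1, 1.15].

(b) $\dim L-\dim\mathbf c=2\delta(\mathbf c)+\dim S$ [Sp, II.10.15].

The last term in (b) is the rank of $D$: the image of $\sigma$ is quasi-semisimple, and $S$ is a maximal torus of its centralizer.

Let $\mathcal C$ be the finite set of pairs $(P,\mathbf c)$ with $\mathbf c$ a unipotent $L$-class in $D$. We usually write $\mathbf c$ for the pair.

The variety $\tilde D=L\times^B\mathfrak u$ is smooth and irreducible of dimension $\dim L-\dim S$. Conjugation gives a proper map $\mu:\tilde D\to D$, with fibre $\mathcal B^P_g$ at a unipotent element $g$. By (a) and (b), $\mu$ is semismall, $\dim\tilde D-\dim\mathbf c=2\delta(\mathbf c)$, and $\mu^{-1}(\mathbf c)$ has codimension $\delta(\mathbf c)$.

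As in 1.4(a), we have $H_L^*(\tilde D)=H_B^*(\mathfrak u)=R$. Under this identification, restriction to $\mathcal B_g^P$ is $\rho$.

**Lemma 2.2.** *Let $\mathbf c\in\mathcal C$ and $\delta=\delta(\mathbf c)$. There is an irreducible component $Y_0$ of $\bar{\mathbf c}\cap\mathfrak u$, of codimension $\delta$ in $\mathfrak u$, whose class $f\in R^\delta$ has the following property. For every $g\in\bar{\mathbf c}$, some irreducible closed subvariety $C\subset\mathcal B_g^P$ of dimension $\delta$ satisfies $\int_C\rho(f)\ne0$.*

Take first $g\in\mathbf c$. By the decomposition theorem [BBD], used as in [BM], the complex $K=\mu_*\bar{\mathbf Q}_l[\dim\tilde D]$ is a semisimple $L$-equivariant perverse sheaf. The sum of its constituents with support $\bar{\mathbf c}$ is the intersection complex of the local system $R^{2\delta}\mu_*\bar{\mathbf Q}_l|_{\mathbf c}$. This local system comes from the permutation action on the $\delta$-dimensional components of $\mathcal B_g^P$, so it has a constant summand. We obtain equivariant morphisms
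$$\bar{\mathbf Q}_{l,\bar{\mathbf c}}[\dim\mathbf c]\longrightarrow IC(\bar{\mathbf c},\bar{\mathbf Q}_l)[\dim\mathbf c]\longrightarrow K$$
whose composite is nonzero on the stalks at $g$.

The composite is an equivariant cohomology class of degree $2\delta$ on $\tilde D$, with support in $\mu^{-1}(\bar{\mathbf c})$ and with nonzero restriction to $\mathcal B_g^P$. The support has codimension $\delta$ in a smooth variety. So the class is a linear combination of the classes of its components of codimension $\delta$. These components have the form $L\times^BY_0$, and the class of one of them is nonzero in $H^{2\delta}(\mathcal B^P_g)$. This gives $Y_0$ and a component $C$ of $\mathcal B^P_g$ with nonzero integral.

Now let $g'\in\bar{\mathbf c}$. Choose a smooth irreducible curve $\Sigma$, a point $a\in\Sigma$ and a morphism $h:\Sigma-\{a\}\to L$ such that $z\mapsto h(z)gh(z)^{-1}$ extends to $a$ with value $g'$. The cycles $h(z)C$ specialize at $a$ to a $\delta$-cycle in $\mathcal B^P_{g'}$, on which the integral of $\rho(f)$ is still nonzero. One component of this cycle has the required property. ∎

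**2.3.** For each $\mathbf c\in\mathcal C$ we fix $Y_0$ as in the lemma. Let $f_{\mathbf c}\in R^{\delta(\mathbf c)}$ be its class and let $Y_{\mathbf c}\subset\mathcal U$ be its inverse image. Classes in $\bar{\mathbf c}-\mathbf c$ have larger $\delta$, so $Y_0\cap\mathbf c$ is dense in $Y_0$.

Let $E_{\mathbf c}\subset R^{\delta(\mathbf c)}$ be the span of the $W$-translates of $f_{\mathbf c}$. We shall see in 5.3 that it is irreducible and independent of the choice of $Y_0$.

## 3. A variety of pairs

**3.1.** Fix a bounded set $\Omega$ and a large $n$. Put
$$\mathbf U=\sigma I/I_n,\qquad\mathbf Z=\{(\gamma,xI)\in\mathbf U\times\Omega;\ x^{-1}\gamma x\in\sigma I\}.$$
The projection $\pi:\mathbf Z\to\mathbf U$ is proper and $I$-equivariant. By 1.4 both varieties map to $S$. We denote their fibres by $U_s=\mathcal U_s/I_n$ and $Z_s$, and put $U=U_1$, $Z=Z_1$, $d=\dim U$.

For $\mathcal B(y)\subset\Omega$, let $\mathbf Z^y$ and $Z^y_s$ be the parts where $xI\in\mathcal B(y)$. Let $\mathcal W_\Omega=\{y\in\tilde W^\sigma;\ \mathcal B(y)\subset\Omega\}$.

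**Lemma 3.2.** *The variety $\mathbf Z^y$ is empty unless $y\in\mathcal W_\Omega$. For $y\in\mathcal W_\Omega$, the map $\mathbf Z^y\to S$ is a trivial fibration with irreducible fibres of dimension $d$.*

A point of $\mathbf Z^y$ gives $\sigma I\dot yI=I\dot yI\sigma$, so $y$ is fixed by $\sigma$.

For such $y$ we have $\dot y^{-1}\sigma\dot y\in\sigma I$. Hence the fibre of $\mathbf Z^y\to\mathcal B(y)$ at $\dot yI$ is
$$\sigma(I\cap\dot yI\dot y^{-1})/I_n=\sigma TH_y/I_n.$$
Conjugating by the section in 1.2(a), we get an isomorphism
$$\mathbf Z^y\cong S\times T_1\times\mathcal B(y)\times H_y/I_n\cong S\times T_1\times I^+/I_n$$
over $S$. ∎

**Lemma 3.3.** *For $s$ in a dense open subset of $S$, each $Z_s^y$ with $y\in\mathcal W_\Omega$ is open and closed in $Z_s$, and $\pi$ maps it isomorphically onto $U_s$.*

Let $y\in\mathcal W_\Omega$. Then $\sigma$ fixes the barycentres of $\mathfrak a$ and $y\mathfrak a$. By averaging, their difference is the image of a vector in $X_*(S)\otimes\mathbf R$. An affine root which separates the two alcoves takes different values at their barycentres, so its gradient is nontrivial on $S$. By 1.2(b), for $s$ in a dense open set, $\dot yI$ is the only fixed point of $s$ in $\mathcal B(y)$. We choose $s$ so that this holds for all $y\in\mathcal W_\Omega$.

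Let $\gamma\in U_s$. We claim that exactly one point of $Z_s^y$ lies over $\gamma$. The semisimple part of $\gamma$ in $\hat I/I_n$ lies in $I/I_n$ and maps to $s$ in $I/I^+$. After conjugating by $I$ we may assume that it equals $s$.

The automorphism $xI\mapsto\gamma x\sigma^{-1}I$ of $\mathcal B(y)$ then commutes with $s$. So it fixes $\dot yI$, which means that $(\gamma,\dot yI)\in Z_s^y$.

Conversely, let $(\gamma,xI)\in Z_s^y$. Then $\gamma$ lies in the closed subgroup $(\hat I\cap x\hat Ix^{-1})/I_n$, and hence so does $s$. The normal subgroup $(I\cap xIx^{-1})/I_n$ has index a power of $p$, so it contains $s$. Thus $s$ fixes $xI$, and $xI=\dot yI$.

The claim and 1.1 show that $Z_s^y\to U_s$ is an isomorphism. So $Z_s^y$ is the image of a section of $Z_s\to U_s$, and is closed. These finitely many closed sets partition $Z_s$, so they are also open. ∎

For $s=1$ the pieces $Z_s^y$ are in general not closed. The next result says that the decomposition survives in homology. We identify $H_*^T(U)$ with $R$ by $f\mapsto f\cap[U]$.

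**Proposition 3.4.** *There is a decomposition of graded $R$-modules $H^T_*(Z)=\bigoplus_{y\in\mathcal W_\Omega}M_y$ such that*

(a) *$\rho(f)\xi=y(f)\xi$ for all $f\in R$ and $\xi\in M_y$;*

(b) *$\pi_*:M_y\to R$ is an isomorphism.*

Consider the same assertion for $Z_s\to U_s$. If $s$ is as in Lemma 3.3, it holds with $M_y=H_*^T(Z_s^y)$, by 1.4(b). It remains to see that its truth does not depend on $s$.

For a $T$-variety $X$ over $S$, let $\mathcal H^i(X)$ be the $i$-th direct image with compact supports of $\bar{\mathbf Q}_l$ under $X\times^T\mathbf E\to S$. By Lemma 3.2, the map $\mathbf Z^y\times^T\mathbf E\to S\times\mathbf E/T$ is a locally trivial fibration. Its direct images with compact supports are therefore local systems. Since $\mathbf E/T$ is smooth and proper, the $\mathcal H^i(\mathbf Z^y)$ are local systems on $S$. The long exact sequences for the partition of $\mathbf Z$ show that the $\mathcal H^i(\mathbf Z)$ are local systems. The same is true of the $\mathcal H^i(\mathbf U)$.

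The stalks of these local systems at $s$ are dual to the groups $H_j^T(Z_s)$ and $H_j^T(U_s)$, in a range of degrees which grows with $\mathbf E$. Multiplication by $f$, multiplication by $\rho(f)$, the map $\pi_*$ and the identifications for different $\mathbf E$ are all transposes of morphisms of local systems. As $S$ is connected, the fibre functors at any two of its points are isomorphic. Such an isomorphism carries the decomposition at a general $s$ to the required one at $s=1$. ∎

## 4. Reductions of a topologically unipotent element

**4.1.** Let $(P,\mathbf c)\in\mathcal C$. We say that $\gamma\in\sigma\Gamma$ *reduces into* $\bar{\mathbf c}$ if some $\Gamma$-conjugate of $\gamma$ lies in $\sigma P$ and has image in $\bar{\mathbf c}$. By 2.1, this conjugate can be taken in $\mathcal U$.

For a bounded set $\Omega$, let $\mathcal U(\Omega,\mathbf c)$ be the set of $\gamma'\in\mathcal U$ such that, for every $xI\in\Omega\cap\mathcal B_{\gamma'}$, the image of $x^{-1}\gamma'x$ in $D$ lies outside $\bar{\mathbf c}$. This set is stable under conjugation by $I$.

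**Lemma 4.2.** *Let $\gamma$ be topologically unipotent. Let $C\subset\mathcal B_\gamma$ be a projective subvariety such that $x^{-1}\gamma x\in\mathcal U(\Omega,\mathbf c)$ for all $xI\in C$. Then $\rho(y(f_{\mathbf c}))=0$ in $H^*(C)$ for every $y\in\mathcal W_\Omega$.*

Let $Z'\subset Z$ be the closed set of pairs $(\gamma',xI)$ for which $x^{-1}\gamma'x$ has image in $\bar{\mathbf c}$. Then $U^\circ=U-\pi(Z')$ is open and equals $\mathcal U(\Omega,\mathbf c)/I_n$.

The pairs $(\gamma',xP^+)$ with $(\gamma',xI)\in Z$ form a $T$-equivariant $B$-bundle over $Z$. The formula $x^{-1}\gamma'x$ defines a $T$-invariant, $B$-equivariant map from this bundle to $\mathfrak u$. The induced homomorphism $R=H_B^*(\mathfrak u)\to H_T^*(Z)$ is $\rho$. Since $f_{\mathbf c}$ vanishes on $\mathfrak u-\bar{\mathbf c}$, the class $\rho(f_{\mathbf c})$ vanishes on $Z-Z'$, and so on $\pi^{-1}(U^\circ)$.

By Proposition 3.4 there is $\xi\in M_y$ with $\pi_*\xi=1$, and then
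$$y(f_{\mathbf c})=\pi_*(\rho(f_{\mathbf c})\xi).$$
Restricting to the smooth open set $U^\circ$, we find that $y(f_{\mathbf c})=0$ in $H_T^*(U^\circ)=H^*_{I/I_n}(U^\circ)$.

Finally, the $I/I_n$-bundle $\{xI_n;\ xI\in C\}$ over $C$ maps equivariantly to $U^\circ$ by $x^{-1}\gamma x$. The composite $R\to H^*_{I/I_n}(U^\circ)\to H^*(C)$ is $\rho$, and it kills $y(f_{\mathbf c})$. ∎

**Theorem 4.3.** *For a topologically unipotent $\gamma$ and for $\mathbf c\in\mathcal C$, the following are equivalent:*

(i) *$\gamma$ reduces into $\bar{\mathbf c}$;*

(ii) *$f_{\mathbf c}\notin J_\gamma$;*

(iii) *$E_{\mathbf c}\not\subset J_\gamma$.*

Under (i) we may assume that $\gamma\in\sigma P$ has image $g\in\bar{\mathbf c}$. Then $\mathcal B^P_g\subset\mathcal B_\gamma$, and Lemma 2.2 gives (ii). Clearly (ii) implies (iii).

If (i) fails, every conjugate of $\gamma$ in $\mathcal U$ lies in $\mathcal U(\Omega,\mathbf c)$, for every $\Omega$. Lemma 4.2 then applies to all $C$ and all $y\in\tilde W^\sigma$, so $E_{\mathbf c}\subset J_\gamma$. ∎

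## 5. Generic lifts

**5.1.** A *lift* of $(P,\mathbf c)\in\mathcal C$ is an element of $\sigma P$ with image in $\mathbf c$. A subset of $\sigma P$ is called *closed* if it is the inverse image of a closed subset of some $\sigma P/P_n$.

Let $Y$ be the set of lifts of $\mathbf c$, or the set $Y_{\mathbf c}$. A property holds for *very general* $\gamma\in Y$ if it holds outside a countable union of closed sets, none of which contains $Y$.

Such a union never exhausts $Y$. Indeed, the varieties $Y/P_n$ are irreducible, and they and the given closed sets are defined over a countable algebraically closed subfield $\mathbf k_0\subset\mathbf k$. Since $\mathbf k$ is uncountable, we can choose successively compatible points of the $Y/P_n$ which are generic over $\mathbf k_0$. We say that the resulting element of $Y$ is *generic over* $\mathbf k_0$.

**Lemma 5.2.** *Let $(P,\mathbf c)\in\mathcal C$, let $\delta=\delta(\mathbf c)$ and let $\gamma\in Y_{\mathbf c}$ be very general. For any irreducible projective subvariety $C\subset\mathcal B_\gamma$ of dimension $m$ there are elements $a_w\in R^{\delta-m}$, $w\in W$, such that*
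$$\sum_{w\in W}a_w\,w(f)=\Big(\int_C\rho(f)\Big)f_{\mathbf c}$$
*for every homogeneous $f\in R$ of degree at most $m$. If $C\subset P/I$, one can take $a_w=0$ for $w\notin W_P$.*

Choose $\mathbf k_0$ so that, for all $\Omega$ and $n$, the map $Z\to U$, the line bundles defining $\rho$ and the subvariety $Y=Y_{\mathbf c}/I_n$ are defined over $\mathbf k_0$. Take $\gamma$ generic over $\mathbf k_0$. Given $C$, choose $\Omega\supset C$; if $C\subset P/I$, take $\Omega=P/I$.

Through $\gamma$, the field $\mathbf k$ is an extension of $\mathbf k_0(Y)$. As such it is isomorphic to an algebraic closure of $\mathbf k(Y)$, since the two have the same transcendence degree. So the fibre $\pi^{-1}(\gamma)$, with its line bundles, is isomorphic as a scheme to the geometric generic fibre of $\pi^{-1}(Y)\to Y$. Transport $C$ to that fibre and let $V\subset\pi^{-1}(Y)$ be the closure of its image. Then $\dim V=\dim Y+m$. There is a rational number $b>0$ such that, non-equivariantly,
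$$\pi_*(\rho(f)[V])=b\Big(\int_C\rho(f)\Big)[Y]\qquad(f\in R^m).$$

By 1.1(a), lift $b^{-1}[V]$ to $\xi\in H^T_{2\dim Y+2m}(\pi^{-1}(Y))$. The group $H_j^T(Y)$ is zero for $j>2\dim Y$. For $j=2\dim Y$ it is spanned by $[Y]$ and maps isomorphically to its non-equivariant counterpart. Therefore
$$\pi_*(\rho(f)\xi)=\Big(\int_C\rho(f)\Big)[Y]\quad\text{in }H^T_*(Y)$$
whenever $\deg f\le m$.

Push this identity forward to $U$, where $[Y]$ becomes $f_{\mathbf c}$. Write the image of $\xi$ in $H_*^T(Z)$ as $\sum_y\xi_y$ with $\xi_y\in M_y$. By Proposition 3.4, the left side becomes $\sum_y\pi_*(\xi_y)\,y(f)$. Since $\dim Y=d-\delta$, we have $\pi_*(\xi_y)\in R^{\delta-m}$. Grouping the $y$ according to their images in $W$ gives the $a_w$. ∎

**Proposition 5.3.** *The $W$-module $E_{\mathbf c}$ is irreducible and does not depend on the choice in 2.3. It occurs once in $R^{\delta(\mathbf c)}$ and does not occur in lower degrees. In particular, $E_{\mathbf c}\cong E_{\mathbf c'}$ implies $E_{\mathbf c}=E_{\mathbf c'}$ and $\delta(\mathbf c)=\delta(\mathbf c')$.*

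Put $\delta=\delta(\mathbf c)$. Take a very general $\gamma\in Y_{\mathbf c}$ and a subvariety $C\subset P/I$ as in Lemma 2.2. In Lemma 5.2 we then have $m=\delta$, so the $a_w$ are scalars. The element $a=\sum a_ww$ of the group algebra kills $R^j$ for $j<\delta$, and maps $R^\delta$ onto the line spanned by $f_{\mathbf c}$.

Decompose each $R^j$, $j\le\delta$, into irreducible summands. Each summand is stable under $a$, and $a$ has total rank one. So $a$ is nonzero on exactly one summand, and no other summand is isomorphic to it. This summand contains $f_{\mathbf c}$, hence equals $E_{\mathbf c}$.

Let $f'$ come from another choice in 2.3. Apply Lemma 5.2 to a subvariety on which $\rho(f')$ has nonzero integral. It shows that $f_{\mathbf c}$ lies in the span of the $W$-translates of $f'$. That span is also irreducible, so it equals $E_{\mathbf c}$. ∎

**5.4.** The element $a$ above is supported on $W_P$. So the same argument applies to the $W_P$-module generated by $f_{\mathbf c}$, and $E_{\mathbf c}$ is obtained from that module by truncated induction. For connected groups over $\mathbf C$ this module is the Springer representation attached to $\mathbf c$ and the constant local system [H]. Thus in that case $E_{\mathbf c}$ is the representation considered in [L3]. We do not use this identification.

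**Theorem 5.5.** *Let $\mathbf c,\mathbf c'\in\mathcal C$; they may belong to different parahoric subgroups.*

(a) *If $E_{\mathbf c}\subset RE_{\mathbf c'}$, then every lift of $\mathbf c$ reduces into $\bar{\mathbf c}'$.*

(b) *If $E_{\mathbf c}\not\subset RE_{\mathbf c'}$, then a very general lift of $\mathbf c$ does not reduce into $\bar{\mathbf c}'$.*

*Call a lift of $\mathbf c$ generic if it reduces only into those $\bar{\mathbf c}''$, $\mathbf c''\in\mathcal C$, for which $E_{\mathbf c}\subset RE_{\mathbf c''}$. By* (b), *very general lifts are generic. Let $\mathcal G(\mathbf c)$ be the set of $\Gamma$-conjugates of the generic lifts of $\mathbf c$.*

(c) *If $E_{\mathbf c}\cong E_{\mathbf c'}$, then $\mathcal G(\mathbf c)=\mathcal G(\mathbf c')$. Otherwise $\mathcal G(\mathbf c)\cap\mathcal G(\mathbf c')=\emptyset$.*

For (a), let $\gamma$ be a lift of $\mathbf c$. By Theorem 4.3, $E_{\mathbf c}\not\subset J_\gamma$. Since $J_\gamma$ is an ideal and $E_{\mathbf c}\subset RE_{\mathbf c'}$, we get $E_{\mathbf c'}\not\subset J_\gamma$. By the same theorem, $\gamma$ reduces into $\bar{\mathbf c}'$.

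For (b), let $P,P'$ be the parahoric subgroups of $\mathbf c,\mathbf c'$. For a bounded set $\Omega$, consider the $\gamma\in\sigma P$ such that, for some $xI\in\Omega$, the element $x^{-1}\gamma x$ lies in $\sigma P'$ and has image in $\bar{\mathbf c}'$. They form a closed set, because $\Omega$ is projective. The union of these countably many closed sets consists of all elements of $\sigma P$ which reduce into $\bar{\mathbf c}'$.

Suppose that the conclusion of (b) fails. Then one of these closed sets contains all lifts of $\mathbf c$. A very general $\gamma\in Y_{\mathbf c}$ is a lift of $\mathbf c$, so it reduces into $\bar{\mathbf c}'$. By Theorem 4.3 there is an irreducible $C\subset\mathcal B_\gamma$ of dimension $\delta(\mathbf c')$ with $\int_C\rho(f_{\mathbf c'})\ne0$. Lemma 5.2 with $f=f_{\mathbf c'}$ gives $f_{\mathbf c}\in RE_{\mathbf c'}$. This ideal is $W$-stable, so it contains $E_{\mathbf c}$, contrary to the hypothesis.

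For (c), an element of $\mathcal G(\mathbf c)\cap\mathcal G(\mathbf c')$ gives $E_{\mathbf c}\subset RE_{\mathbf c'}$ and $E_{\mathbf c'}\subset RE_{\mathbf c}$. Comparing degrees, we get $E_{\mathbf c}=E_{\mathbf c'}$.

Conversely, let $E_{\mathbf c}\cong E_{\mathbf c'}$, so that the two are equal by Proposition 5.3. Let $\gamma$ be a generic lift of $\mathbf c$. By (a), $\gamma$ is conjugate to a lift $\gamma'$ of some class $\mathbf c''\subset\bar{\mathbf c}'$. Genericity gives $E_{\mathbf c}\subset RE_{\mathbf c''}$, whence
$$\delta(\mathbf c'')\le\delta(\mathbf c)=\delta(\mathbf c').$$
By 2.1(b) this forces $\mathbf c''=\mathbf c'$. The lift $\gamma'$ is generic, since it has the same reductions as $\gamma$ and $E_{\mathbf c}=E_{\mathbf c'}$. So $\mathcal G(\mathbf c)\subset\mathcal G(\mathbf c')$, and equality follows by symmetry. ∎

**5.6.** The variety $Z$ also determines the dimension of $\mathcal B_\gamma$.

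(a) *For a very general lift $\gamma$ of $\mathbf c$ we have $\dim\mathcal B_\gamma=\delta(\mathbf c)$.*

For each $\Omega$, the condition $\dim(\mathcal B_\gamma\cap\Omega)>\delta(\mathbf c)$ is closed. If it held for all lifts, it would hold on $Y_{\mathbf c}$. Then $\dim Z>d$, contradicting Lemma 3.2. The opposite inequality holds because $\mathcal B^P_g\subset\mathcal B_\gamma$.

## 6. Special parahoric subgroups

**Theorem 6.1.** *Assume that $W_P=W$. Let $\gamma$ be a generic lift of $(P,\mathbf c)$. If a $\Gamma$-conjugate of $\gamma$ lies in $\sigma P$ and has image in the $L$-class $\mathbf c'$, then $\mathbf c\subset\bar{\mathbf c}'$. Hence the sets $\mathcal G(\mathbf c)$, for the various unipotent classes $\mathbf c$ in $D$, are pairwise disjoint.*

The class $\mathbf c'$ is unipotent by 1.5, and $E_{\mathbf c}\subset RE_{\mathbf c'}$ by genericity. Let $g$ be the image of $\gamma$, and choose $C\subset\mathcal B_g^P$ with $\int_C\rho(f_{\mathbf c})\neq0$.

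Suppose that $g\notin\bar{\mathbf c}'$, and take $\Omega=P/I$. Every $P$-conjugate of $\gamma$ is a lift of $\mathbf c$. So $x^{-1}\gamma x\in\mathcal U(\Omega,\mathbf c')$ for all $xI\in C$. Since $\mathcal W_\Omega$ maps onto $W_P=W$, Lemma 4.2 shows that $\rho(E_{\mathbf c'})=0$ in $H^*(C)$. Then $\rho(f_{\mathbf c})=0$ in $H^*(C)$, against the choice of $C$. ∎

**6.2.** The hypothesis $W_P=W$ holds if $P$ corresponds to a special vertex fixed by $\sigma$. Indeed, $\tilde W$ is then the semidirect product of its translation subgroup and the Weyl group of $P$. Both factors are $\sigma$-stable, and translations act trivially on $R$.

We deduce the first statement of the introduction. Let $G$ be reductive over $\mathcal O$, with finite étale group of components, and take $P=G^0(\mathcal O)$. A component of $G(\mathbf k)$ which contains a unipotent element has order a power of $p$. Choose $\sigma\in G(\mathcal O)$ over this component, normalizing a Borel subgroup and a maximal torus $A$ of it, both defined over $\mathcal O$. The semisimple part of the reduction of $\sigma$ lies in $A(\mathbf k)$. After multiplying $\sigma$ by an element of $T$, its reduction is unipotent. Then 1.3 holds, and Theorems 5.5 and 6.1 apply.

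For example, let $p=2$, and let $G$ be the extension of $GL_N$ by the inverse transpose automorphism. The non-identity component is the variety of nondegenerate bilinear forms. Let $\bar b$ be such a form over $\mathbf k$ with ${}^t\bar b^{-1}\bar b$ unipotent, and let $b$ be a very general lift to $\mathcal O$. Then every unimodular lattice in $(F^N,b)$ reduces to a form whose congruence class has $\bar b$ in its closure.

**6.3.** Let $F=\mathbf C((t))$ and $\sigma=1$. Let $G$ be connected and defined over $\mathbf C$, with Lie algebra $\mathfrak g$, and let $P=G(\mathcal O)$. Conjugacy classes of maximal tori of $G$ over $F$ correspond to conjugacy classes in $W$ [KL, §1]. Let $KL(\mathbf c)$ be the class which corresponds to the centralizer of a very general lift of $\mathbf c$. We recover the theorem of Yun [Y]:

(a) *The map $KL$ is injective.*

Choose a countable algebraically closed $\mathbf k_0\subset\mathbf C$ over which $G$ and its unipotent classes are defined. Enlarge it so that lifts generic over $\mathbf k_0$ are generic in the sense of 5.5 and satisfy 5.6(a). Each class of maximal tori has a representative $T_w$ defined over $\mathbf k_0((t))$.

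For the Lie algebra $\mathfrak t$ of a maximal torus, let $\mathfrak t^0$ be the lattice on which the differentials of all characters have valuation $\ge0$. Define $\mathfrak t^+$ in the same way with valuation $>0$.

Let $\gamma$ be a lift of $\mathbf c$ which is generic over $\mathbf k_0$. Write $\gamma=x\exp(\eta)x^{-1}$ with $x\in\Gamma$ and $\eta\in\mathfrak t_w^+$. We claim that the coordinates of $\eta$, in a topological basis defined over $\mathbf k_0$, are algebraically independent over $\mathbf k_0$.

Let $\mathfrak t$ be the Lie algebra of the centralizer of $\gamma$. By 5.6(a), the points of $\Gamma/P$ at which $\gamma$ has reduction in $\mathbf c$ form a set of dimension $0$. The parahoric subgroup of the centralizer is connected, so it fixes each of these points. Hence $\mathfrak t\cap\mathfrak g(\mathcal O)=\mathfrak t^0$. Now take annihilators for the constant term of a nondegenerate invariant form. We find that the orthogonal projection $\mathrm{pr}:\mathfrak g(F)\to\mathfrak t$ maps $t\mathfrak g(\mathcal O)$ onto $\mathfrak t^+$.

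Since $\gamma$ is generic over $\mathbf k_0$, each $X\in t\mathfrak g(\mathcal O)$ equals $\gamma^{-1}\partial\gamma$ for some $\mathbf k_0$-derivation $\partial$ of $\mathbf C$, acting on coefficients. Differentiating $\gamma=x\exp(\eta)x^{-1}$ gives
$$X=\mathrm{Ad}(x)\partial\eta+(\mathrm{Ad}(\gamma^{-1})-1)(\partial x\cdot x^{-1}),$$
so $\mathrm{pr}(X)=\mathrm{Ad}(x)\partial\eta$. Thus $\partial\eta$ can be any element of $\mathfrak t_w^+$, and the claim follows.

Suppose now that $KL(\mathbf c)=KL(\mathbf c')$, and choose $\gamma',\eta'$ for $\mathbf c'$ in the same way. By the claim, an automorphism of $\mathbf C$ over $\mathbf k_0$ carries $\eta$ to $\eta'$. It carries $\gamma$ to a generic lift of $\mathbf c$ which is conjugate to $\gamma'$. Theorem 6.1 gives $\mathbf c=\mathbf c'$.

**6.4.** In small characteristic one cannot replace the lifts in Theorem 6.1 by their centralizers. Take $G=SL_2$ and $F=\mathbf k((t))$ with $p=2$.

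An element with trace $\tau\ne0$ has as centralizer the norm one torus of the quadratic algebra $z^2+z=\tau^{-2}$. This algebra is isomorphic to $z^2+z=\tau^{-1}$. For a general lift of the regular unipotent class, $\tau$ is general in $t\mathcal O$. For a general lift of $1$, it is general in $t^2\mathcal O$.

Modulo elements of the form $z^2+z$, we have $at^{-2}+bt^{-1}\equiv(\sqrt a+b)t^{-1}$. So both classes lead to the same family of wildly ramified tori, attached to the equations $z^2+z=ct^{-1}$ with $c\ne0$. The lifts themselves are distinguished by the valuation of $\tau$, in accordance with Theorem 6.1.
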